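\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}

\def\re{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cF{{\mathcal F}}
\def\cC{{\mathcal C}}
\def\fs{{\mathfrak s}}

\begin{document}
\title[Closed characteristics and virtual stability]{Closed characteristics and stability on the universal covering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Weinstein conjecture for stable Hamiltonian structures to structures that have a bounded stabilising form only on the universal covering. The result holds on every closed oriented irreducible 3-manifold whose fundamental group is not virtually solvable, and it gives a non-contractible closed characteristic.
\end{abstract}

\maketitle

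\section{Results}

Consider a closed, connected, oriented 3-manifold $N$ with a {\it Hamiltonian structure}, that is, a smooth closed 2-form $\omega$ without zeros. Let $F$ be a vector field that spans $\ker\omega$ with its natural orientation. Its periodic orbits are the {\it closed characteristics} of $\omega$. Every volume preserving flow without rest points arises in this way.

Closed characteristics need not exist. The horocycle flow has none, and there are smooth examples on every $N$ \cite[Remark 1.2]{GMPR}. The positive results require an auxiliary 1-form. One calls $\omega$ {\it stable} if there are a 1-form $\lambda$ and a function $f$ on $N$ with
\[\lambda(F)>0,\qquad d\lambda=f\,\omega .\]
When $f\equiv1$ we have a Reeb flow, and Taubes \cite{T3} proved that it has a closed orbit. Hutchings and Taubes \cite{HT} proved the same for all stable structures, unless $N$ is a torus bundle over the circle (see also \cite{Re}).

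In many natural examples such a form exists only on a covering. Fix a Riemannian metric on $N$, and lift it, together with $\omega$ and $F$, to the universal covering $\tilde N$. We call $\omega$ {\it virtually stable} if there are a smooth 1-form $\lambda$ and a function $f$ on $\tilde N$ with
\begin{equation}
\inf\lambda(F)>0,\qquad d\lambda=f\,\omega,\qquad \sup\,(|\lambda|+|f|)<\infty .
\label{vs}
\end{equation}
No relation between $\lambda$ and the deck group is assumed. The problem we study is whether (\ref{vs}) forces a closed characteristic.

The case $f\equiv1$ is that of the {\it virtually contact} structures of Cieliebak, Frauenfelder and Paternain \cite{CFP}. These include the energy levels of a magnetic flow above the Ma\~n\'e critical value. Their closed characteristics were studied by Bae \cite{B} and by Bae, Wiegand and Zehmisch \cite{BWZ}. Under further bounds on the derivatives of $\lambda$, these authors find one in dimension three when $\ker\lambda$ is overtwisted or $\pi_2(N)\neq0$. To our knowledge there is no earlier result for general $f$. We prove the following.

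\medskip

\noindent{\bf Theorem.} {\it Let $N$ be a closed oriented irreducible 3-manifold whose fundamental group is not virtually solvable. Then every virtually stable Hamiltonian structure on $N$ has a non-contractible closed characteristic.}

\medskip

The theorem applies, for instance, to all closed oriented hyperbolic 3-manifolds. A virtually stable structure can be neither stable nor virtually contact, and the lift of $\omega$ need not have any bounded primitive (Remark \ref{example}). Irrational linear flows on $T^3$ show that some condition on $\pi_1(N)$ is necessary. For virtually solvable groups the covering brings nothing new, at least when $\lambda$ has bounded derivatives (Remark \ref{solvable}). We do not treat reducible manifolds.

The proof has two parts. The first makes no use of (\ref{vs}). We embed a thickening of a finite covering of $(N,\omega)$ in a closed near-symplectic 4-manifold with non-zero Seiberg--Witten invariants. A theorem of Gerig \cite{G1,G2} then gives holomorphic curves of bounded genus that cross the thickening, however much it is stretched. The second part bounds the length of the slices of these curves. Because the genus is bounded, a curve can be cut at boundedly many places into pieces whose fundamental groups have cyclic image in $\pi_1(N)$. On each piece $\lambda$ can be averaged, and there the curve behaves as if $\omega$ were stable.

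Several ideas are borrowed. Chen \cite{Ch} found Reeb orbits by stretching Taubes' canonical curve along a contact hypersurface. Stretching along a hypersurface that is not stable, and the exponential area bound that goes with it, are due to Fish and Hofer \cite{FH}. Kronheimer and Mrowka \cite{KM} embedded tautly foliated manifolds in closed symplectic manifolds, and Gay and Kirby \cite{GK} built near-symplectic forms from convex and concave pieces. Our use of Runge approximation resembles that of Enciso and Peralta-Salas \cite{EP} for Beltrami fields.

\section{Proofs}

We begin with the two remarks mentioned above.

\begin{Remark}\label{example}{\rm
Let $\pi:N\to\Sigma$ be the unit circle bundle of a closed oriented hyperbolic surface with area form $\sigma$. Let $V$ generate the circle action, and let $\psi$ be the connection form, with $d\psi=\pi^*\sigma$. Take a closed 1-form $\beta$ on $\Sigma$ with $|\beta|<1$ whose kernel has a dense leaf, for example the real part of a generic small holomorphic 1-form. Put
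\[\omega=\pi^*\sigma+\pi^*\beta\wedge\psi .\]
Then $F=V+W$, where $W$ is the horizontal lift of the vector field $\sigma$-dual to $\beta$. On the hyperbolic plane $\sigma$ has a primitive $\theta$ of norm one. The form $\lambda=\psi-\pi^*\theta$ satisfies (\ref{vs}) with $f=0$.

The integral of $\omega$ over a suitable vertical torus is not zero. By Stokes' theorem on large squares in the plane covering this torus, $\omega$ has no bounded primitive on $\tilde N$.

Nor is $\omega$ stable. If it were, averaging would give a stabilising form $\lambda'$ invariant under $V$, with $d\lambda'=f'\omega$. The function $f'$ is invariant under $V$ and $F$, so it is constant. It is zero because $\omega$ is not exact. Thus $\lambda'$ is closed and positive on the fibre over a zero of $\beta$. This is impossible, since the fibre is a torsion class.}
\end{Remark}

\begin{Remark}\label{solvable}{\rm
Suppose that $\pi_1(N)$ is virtually solvable and that all derivatives of $\lambda$ are bounded. The closed convex hull of the translates of $\lambda$ is compact in $C^\infty_{\rm loc}$. By amenability it contains an invariant form, so $\omega$ is stable. Combining the Theorem with \cite{HT}, we see that an irreducible $N$ carrying such a $\lambda$ and no closed characteristic is a torus bundle, whatever we assume about $\pi_1(N)$.}
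\end{Remark}

\subsection{A finite covering}

\begin{Lemma}\label{cover}
A manifold $N$ as in the Theorem has a finite covering $N'$ with a smooth co-oriented taut foliation whose Euler class in $H^2(N';\Z)$ is not zero.
\end{Lemma}

\begin{proof}
We use geometrisation; see \cite{AFW}. If $N$ is hyperbolic or has a hyperbolic piece, then a finite covering fibres over the circle \cite{Ag,PW}. The fibre has genus at least two, and the fibration is the required foliation.

Otherwise $N$ is a Seifert manifold with hyperbolic base or a non-geometric graph manifold. After passing to a finite covering, it is either an oriented circle bundle over a closed oriented surface of genus at least two, or a union of products $B\times S^1$ glued along incompressible tori, with each $B$ oriented and of genus at least two \cite[Lemma 2.1]{KL}. This description is inherited by finite coverings.

Let $\varphi$ be a fibre. It has infinite order in the residually finite group $\pi_1(N)$. So there is a homomorphism $h$ to a finite group with $h(\varphi^4)\ne1$. Pass to the covering given by $h^{-1}(\langle h(\varphi)\rangle)$. There $\varphi$ lifts to a fibre with
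\begin{equation}
4[\varphi]\neq0\quad\text{in }H_1(\,\cdot\,;\Z).
\label{four}
\end{equation}

If there are gluing tori, choose in each piece the vertical torus over an interior non-separating curve of the base. Pass to the double covering dual to the union of these tori. Each piece has connected preimage, each gluing torus has two lifts, and $\varphi$ lifts. Thus (\ref{four}) persists, and no edge separates the dual graph.

In both cases we now cut the piece containing $\varphi$ along two more vertical tori. We do this so as to split off $P_0=B_0\times S^1$, where $B_0$ has genus one, two boundary circles and connected complement in the base. The manifold is now a union of products $P_i=B_i\times S^1$ whose dual graph has no separating edge. By Robbins' theorem \cite{Ro} we can orient the edges so that each lies on a directed cycle.

Foliate $P_i$ by the kernel of $d\theta_i$, where $\theta_i$ is the circle coordinate. Replace each gluing torus by $T^2\times[-1,1]$, with the last coordinate $r$ increasing in the direction of the edge. We may assume that the forms $d\theta_i$ on the two sides are constant forms $\eta_\pm$ on $T^2$. For $\pm r\ge0$ use the integrable form
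\[a(r)\,\eta_\pm+b(r)\,dr .\]
Here $a,b\ge0$, the function $a$ vanishes only at $0$ and is flat there, $b(0)=1$, and $(a,b)=(1,0)$ near $r=\pm1$. This gives a smooth co-oriented foliation $\cF_+$.

Every leaf other than the tori $r=0$ meets a transverse fibre. Each of these tori meets a closed transversal that follows a directed cycle and winds sufficiently often around the fibre in each piece. So $\cF_+$ is taut. Replacing $d\theta_0$ by $-d\theta_0$ gives a second taut foliation $\cF_-$.

Choose a section of $T\cF_+$ which is $S^1$-invariant on $P_0$, and is a non-zero constant vector in $\ker\eta_\pm\subset TT^2$ on the two half-collars next to $P_0$. It is also a section of $T\cF_-$. The two oriented bundles agree beyond these half-collars and have opposite orientations on $P_0$. Hence their Euler classes differ by the dual of $\pm2\chi(B_0)[\varphi]=\mp4[\varphi]$. By (\ref{four}), one of them is not zero.
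\end{proof}

Virtual stability passes to $N'$, and a non-contractible closed orbit in $N'$ projects to one in $N$. From now on we write $N$ for $N'$, and $\cF$ for the foliation.

\subsection{Two forms on one 4-manifold}

A boundary component $Y$ of a symplectic 4-manifold with form $\Omega$ is {\it weakly convex} for a positive contact structure $\ker\alpha$ if $\alpha\wedge\Omega>0$ on $Y$. We need the capping theorem of Eliashberg and Etnyre \cite{El,Et} in the following form.

\begin{Lemma}\label{cap}
For each closed connected contact 3-manifold $(Y,\xi)$ there is a compact smooth 4-manifold $P$ with $\partial P=-Y$ and $b^+(P)\ge1$, such that $H^2(P;\re)\to H^2(Y;\re)$ is onto, and such that any symplectic form for which $(Y,\xi)$ is a weakly convex boundary extends symplectically over $P$.
\end{Lemma}

\begin{proof}
We recall the construction in \cite{Et}, which involves only a collar of $Y$. One attaches symplectic 2-handles along a Legendrian link, chosen from an open book of $(Y,\xi)$, so that the new boundary $Y'$ is a homology sphere. One adds a collar to make $Y'$ strongly convex, and glues in a rescaled concave filling of $Y'$. As a smooth manifold the result does not depend on the symplectic form.

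A class in $H^2(Y;\re)$ extends over the 2-handles, and then over the filling because $H^2(Y';\re)=0$. By Stokes' theorem, the symplectic class of a concave filling of a homology sphere has positive square.
\end{proof}

A closed 2-form $\Omega$ on an oriented 4-manifold is {\it near-symplectic} if at each point either $\Omega^2>0$, or $\Omega=0$ and $\nabla\Omega$ has rank three. Equivalently, for some metric it is self-dual and transverse to the zero section of $\Lambda^+$ \cite[Proposition 1]{ADK}.

Fix a 1-form $\lambda_0$ on $N$ with $\lambda_0(F)=1$. The form $\Omega_1=\omega+d(t\lambda_0)$ on $\re\times N$ is symplectic for small $|t|$.

\begin{Proposition}\label{embed}
There are $\delta>0$, a closed connected oriented 4-manifold $X\supset[-\delta,\delta]\times N$ with $b^+(X)\ge2$, a symplectic form $\Omega_0$ on $X$, and a near-symplectic form $\Omega$ on $X$, such that:
\begin{enumerate}[(i)]
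\item on $[-\delta,\delta]\times N$ the form $\Omega$ is symplectic and equal to $\Omega_1$;
\item $c_1(X,\Omega_0)$ has non-zero restriction to $H^2(N;\Z)$;
\item $H^2(X;\re)\to H^2(N;\re)$ is onto.
\end{enumerate}
\end{Proposition}

\begin{proof}
{\it Step 1: the symplectic form.} On $T^3=(\re/2\pi\Z)^3$ put
\[\alpha_m=\cos(mz)\,dx-\sin(mz)\,dy,\qquad \xi_m=\ker(\alpha_m+dz),\qquad m\ge1 .\]
Since $d\alpha_m=m*\alpha_m$, these are positive contact structures. As Giroux observed \cite{Gi}, the upper boundary of an interval times $T^3$, with the form
\begin{equation}
dx\wedge dy+dr\wedge dz ,
\label{flat}
\end{equation}
is weakly convex for all the $\xi_m$. The symmetry $(r,z)\mapsto(-r,-z)$ shows that the lower boundary is weakly convex too.

By Eliashberg and Thurston \cite{ET}, the foliation $\cF$ gives a symplectic form on $[-1,1]\times N$ with weakly convex boundary and with $c_1=e(T\cF)$. To each of the two boundary components join, by a symplectic 1-handle, the lower boundary of a copy of $[-1,0]\times T^3$ with the form (\ref{flat}). Cap off the two connected sums using Lemma \ref{cap}. Extend the two remaining boundary tori to ends $[0,\infty)\times T^3$, again with the form (\ref{flat}).

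We obtain a connected open symplectic manifold $(U,\Omega_0)$ that satisfies (ii) and (iii). Each of the two components of $U\setminus N$ contains an end.

\smallskip

{\it Step 2: approximation.} Identify a tubular neighbourhood of $N$ with $(-3\delta,3\delta)\times N$, so that $\Omega_1$ is symplectic there and induces the orientation of $U$. Let $K=[-2\delta,2\delta]\times N$. Choose a metric on $U$ for which $\Omega_1$ is self-dual near $K$, and which is the flat product metric on the ends.

The operator $D=(d^*,d^-)$ on 1-forms is elliptic, and both $D$ and its adjoint have the unique continuation property. For such an operator on a connected open manifold, the theorems of Lax and Malgrange \cite[Chapter III]{Ma} say the following.
\begin{itemize}
\item The operator is onto on smooth sections.
\item If the complement of a compact set has no relatively compact component, then any solution of $Da=0$ near that set is a $C^\infty$ limit on it of global solutions.
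\end{itemize}

By (iii) there is a closed form $\eta$ on $U$ cohomologous to $\Omega_1$ near $K$. Solve $Db=(0,-\eta^-)$. Then $\eta+db$ is self-dual, and near $K$ we have $\Omega_1-\eta-db=da$ with $d^-a=0$. Adding an exact form to $a$ we may assume $d^*a=0$. Approximating $a$ by global solutions, we find closed self-dual forms $\Omega'$ on $U$ which on $K$ are cohomologous and arbitrarily close to $\Omega_1$.

The exact self-dual forms on $U$ span $\Lambda^+_p$ at each point $p$. By the approximation theorem it is enough to check this on a small ball around $p$. After rescaling, the metric on this ball is as close to the Euclidean one as we wish. In the Euclidean metric each constant self-dual form equals $da_0$, with $a_0$ linear and $Da_0=0$. The Euclidean operator $D:C^{1,1/2}\to C^{0,1/2}$ on the ball has a bounded right inverse, given by its fundamental solution. Nearby operators therefore have uniformly bounded right inverses, and a $C^1$-small correction of $a_0$ solves $Da=0$ for the rescaled metric. This proves the claim.

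By Sard's theorem, adding a small exact self-dual form makes any given self-dual form transverse to zero on the compact manifold $U_3=U\setminus\{r>3\}$. We assume that $\Omega'$ has this property.

On $K$ write $\Omega'-\Omega_1=d\gamma$ with $\gamma$ small. Subtract $d(\chi\gamma)$ from $\Omega'$, where $\chi$ is a fixed cut-off function supported inside $K$ and equal to one on $[-\delta,\delta]\times N$. The new form, still called $\Omega'$, is symplectic on $K$, satisfies (i), and is near-symplectic on $U_3$.

\smallskip

{\it Step 3: making the boundary convex.} On each end consider the exact self-dual form
\[\Theta_m=d\big(e^{m(r-2)}\alpha_m\big)=m\,e^{m(r-2)}(dr\wedge\alpha_m+*\alpha_m).\]
Let $\Omega''=\Omega'+\Theta_m+\varepsilon_m$, where $\varepsilon_m\to0$ is an exact self-dual form that makes $\Omega''$ transverse to zero on $[0,3]\times T^3$. For large $m$ the term $\Theta_m$ dominates at $r=3$. So $\Omega''$ is symplectic there, and the boundary is weakly convex for $\xi_m$. On $[0,1]\times T^3$, however, $\Omega''\to\Omega'$ in $C^\infty$.

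We join the two forms. Let $Z$ be the zero set of $\Omega'$. Choose a closed interval $I\subset(0,1)$ of regular values of $r|_Z$, so that over $I$ the set $Z$ is a finite union of arcs. By transversality there is a diffeomorphism $\Phi$, supported in $(0,1)\times T^3$ and $C^\infty$-close to the identity, such that $\Phi^*\Omega''$ vanishes on these arcs.

Over $I$ write $\Phi^*\Omega''-\Omega'=d\gamma'$ with $\gamma'$ small in $C^\infty$. Since the arcs are contractible, we can subtract the differential of a small function from $\gamma'$ so that $\gamma'$ vanishes at all of their points. Let $\chi(r)$ increase from $0$ to $1$ in the interior of $I$. The form $d(\chi\gamma')$ vanishes on $Z$ and tends to zero in $C^1$ as $m\to\infty$. So for large $m$ we have $|d(\chi\gamma')|\le\frac14|\Omega'|$ over $I$.

As $\Omega'$ is self-dual, $\Omega'+d(\chi\gamma')$ has positive square off $Z$. It vanishes on $Z$, with derivative of rank three. We use $\Omega'$ below $I$, this form over $I$, and $\Phi^*\Omega''$ above $I$. This defines a near-symplectic form $\Omega$ on $U_3$.

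Both boundary components of $U_3$ are weakly convex for $\xi_m$, with respect to $\Omega$ and also with respect to $\Omega_0$. Attach to each the cap that Lemma \ref{cap} provides for $(T^3,\xi_m)$. Both forms extend to the resulting manifold $X$. Properties (i)--(iii) persist, and the two caps give $b^+(X)\ge2$.
\end{proof}

\subsection{Curves of bounded genus}

We first state the result of Gerig that we use. It builds on the work of Taubes for symplectic and near-symplectic forms.

The zero circles of $\Omega$ are of two kinds, twisted and untwisted. By a modification of $\Omega$ in a small neighbourhood of the circles, due to Luttinger, each twisted circle can be traded for two untwisted ones; see \cite{Pe} and \cite[\S1.2]{G1}. So we assume that all circles are untwisted and in Honda's normal form. This does not affect Proposition \ref{embed}.

Let $\fs$ be a spin$^c$ structure whose Seiberg--Witten moduli space has expected dimension zero. Removing a suitable small neighbourhood of the circles leaves a symplectic manifold $X_0$ with concave boundary $Y$. Here $\Omega|_Y=d\mu$ for a non-degenerate contact form $\mu$. Let $\overline X_0$ be $X_0$ with the end $(-\infty,0]\times Y$ attached. An almost complex structure on $\overline X_0$ is {\it admissible} if it is compatible with $\Omega$ on $X_0$ and has the usual translation invariant form on the end.

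If $K_\Omega$ is the canonical bundle of $X_0$, the positive spinor bundle of $\fs$ splits as $E\oplus K_\Omega^{-1}E$. Let $A_\fs\in H_2(X_0,Y;\Z)$ be dual to $c_1(E)$. The main theorem of \cite[\S1.4]{G2}, together with \cite[Proposition 3.16]{G1}, gives the following.

\medskip

\noindent{\it Suppose that $SW_X(\fs)$ is odd, and that $A_\fs\cdot e\ge-1$ for the class $e$ of every embedded symplectic sphere of square $-1$ in $X_0$. Then for generic admissible $J$ there is a $J$-holomorphic current $\cC=\sum m_iC_i$ in $\overline X_0$ that is asymptotic to Reeb orbits and represents $A_\fs$. The connected curves $C_i$ are embedded, pairwise disjoint and of Fredholm index zero, and $m_i=1$ unless $C_i$ is a torus or a plane.}

\medskip

We need to make this uniform in $J$.

\begin{Proposition}\label{curves}
Fix an $\Omega$-compatible almost complex structure $J_*$ on $[-\delta,\delta]\times N$. There are constants $\rho$ and $G$ with the following property. Any compatible $J$ that equals $J_*$ near the boundary is a $C^\infty$ limit of compatible structures $J'$, each having a properly embedded $J'$-holomorphic curve $S\subset(-\delta,\delta)\times N$ such that:
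\begin{enumerate}[(a)]
\item $\int_S\Omega\le\rho$;
\item the sum of the genera of the components of $S$ is at most $G$;
\item the transverse slices $S\cap(\{t\}\times N)$ are non-zero in $H_1(N;\Z)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
By Taubes \cite{T1}, the canonical spin$^c$ structure of $\Omega_0$ and its conjugate have invariant $\pm1$, and $X$ has simple type. The two classes $A_\fs$ differ by the dual of $c_1(X,\Omega_0)$. By (ii), one of them has non-zero intersection with $N$ in $H_1(N;\Z)$. We fix that $\fs$.

Let $e$ be the class of a symplectic sphere of square $-1$ in $X_0$. Simple type and the blow-up formula \cite{FS} give $c_1(\fs)\cdot e=\pm1$. On the other hand $c_1(\fs)\cdot e=1+2A_\fs\cdot e$. So $A_\fs\cdot e\ge-1$, and Gerig's theorem applies.

Extend $J_*$ once and for all to an admissible structure on $\overline X_0$. This also extends $J$. Take a generic $J'$ close to $J$, and let $\cC$ be the resulting current. Below, ``bounded'' means bounded independently of $J$ and $J'$.

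The pair $(\Omega,\mu)$ defines a class in $H^2(X_0,Y;\re)$. Let $\rho$ be its value on $A_\fs$. By Stokes' theorem, $\rho$ bounds the $\Omega$-area of $\cC\cap X_0$, the $\mu$-length of each slice of $\cC$ in the end, and the integral of $d\mu$ over the part of $\cC$ in the end. In particular the asymptotic orbits have total action at most $\rho$.

There are finitely many Reeb orbits of action at most $\rho$. Choose a trivialisation $\tau$ of $\ker\mu$ on a tubular neighbourhood $O$ of their union. Choose a unitary connection on $K_\Omega^{-1}$ which is translation invariant on the end and trivial with respect to $\tau$ over $O$. Let $\kappa$ be its Chern form. The vanishing of the Fredholm index reads
\begin{equation}
\chi(C_i)=2\int_{C_i}\kappa-\sum_{\text{ends of }C_i}CZ_\tau .
\label{index}
\end{equation}

We claim that $\int_\cC\kappa$ is bounded. By (iii) there is a closed form $\kappa'$ on $X$ that equals $\kappa$ on $[-\delta,\delta]\times N$. We may take it to vanish near the closure of $X\setminus X_0$, which has no second cohomology. Then $\int_\cC\kappa'$ depends only on $A_\fs$. The form $\kappa-\kappa'$ vanishes on the region where $J$ varies, so its integral over $\cC\cap X_0$ is bounded by a constant times $\rho$.

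It remains to consider the end. There the part of $\cC$ over any interval of length three has area at most $4\rho$. There is $\hbar>0$ such that, if the integral of $d\mu$ over this part is less than $\hbar$, then its middle third lies in $\re\times O$. This follows from Gromov compactness for currents \cite[Proposition 3.3]{T2}, since a limit on which $d\mu$ vanishes is a union of cylinders over orbits of action at most $\rho$. As $\kappa$ vanishes on $\re\times O$, at most $3\rho/\hbar$ of the intervals $[-k-1,-k]$, $k\geq1$, contribute to $\int_\cC\kappa$. Each of them, and also $[-1,0]$, contributes a bounded amount. The claim follows.

The number of ends of $\cC$, counted with multiplicity, is bounded, and so are their Conley--Zehnder indices. By (\ref{index}), $\sum m_i\chi(C_i)$ is bounded. The positive terms come from planes and spheres. The planes have bounded total multiplicity. By (\ref{index}) and adjunction the spheres have square $-1$. They are disjoint and have multiplicity one, so there are at most $b_2(X)$ of them. Hence every $\chi(C_i)$ is bounded below.

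By the choice of $\fs$, some $C_i$ has non-zero intersection with $N$ in $H_1(N;\Z)$. We let $S$ be its part in $(-\delta,\delta)\times N$.
\end{proof}

\subsection{Stretching the neck}

Let $\xi=\ker\lambda_0$, and let $j$ be a complex structure on $\xi$ compatible with $\omega$. Give $N$ the metric in which $F$ is a unit vector orthogonal to $\xi$ and $|w|^2=\omega(w,jw)$ on $\xi$. Give $\re\times N$ the product metric. Put $\omega_t=\omega+t\,d\lambda_0$, and let $F_t$ span $\ker\omega_t$ with $\lambda_0(F_t)=1$.

Let $L$ be large and $\eta=e^{-L^2}$. From now on $c$ denotes positive constants that do not depend on $L$. Choose an increasing diffeomorphism $\phi:[-L-2,L+2]\to[-\delta,\delta]$ with
\[\phi'=\delta/2\ \text{ for }|s|\ge L+1,\qquad |\phi|+\phi'\le\eta\ \text{ for }|s|\le L .\]
Use $s$ as a coordinate, where $t=\phi(s)$. Then
\[\Omega=\phi'\,ds\wedge\lambda_0+\omega_t .\]
Define $J$ by $J\partial_s=F_t$ and $J|_\xi=j$. It is compatible with $\Omega$, and in the coordinate $t$ it does not depend on $L$ near the boundary. Let $S$ be the curve of Proposition \ref{curves} for a structure $J'$ within distance $\eta$ of $J$.

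For a regular value $s$ let $\Gamma_s$ be the slice of $S$ at height $s$, oriented as the boundary of the part below it. Write $|\Gamma_s|$ for its length and $v$ for its unit tangent vector, and set
\[\ell(s)=\int_{\Gamma_s}\lambda_0,\qquad q(s)=\int_{\Gamma_s}|v-F|^2 .\]
We write $S[s,s']$ for the part of $S$ between two heights.

\begin{Lemma}\label{basic}
For regular values $s$ and $s'$ we have
\begin{equation}
|\ell(s')|+{\rm area}\,S[s,s']\le c\,(|\ell(s)|+1)\,e^{c|s'-s|}.
\label{gronwall}
\end{equation}
The part of $S$ where $|s|\ge L-3$ has area at most $c$. Moreover
\begin{equation}
\int_{S[-L,L]}\big|\,\omega|_S\big|\le c,\qquad \int_{-L}^{L}q(s)\,ds\le c .
\label{defect}
\end{equation}
\end{Lemma}

\begin{proof}
On $J$-complex lines the forms $ds\wedge\lambda_0$ and $\omega_t$ are non-negative, and their sum is uniformly comparable to the area form. Taking $J'$ close enough to $J$, we have on $S$
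\[dA\le c\,(ds\wedge\lambda_0+\Omega).\]
So for $s<s'$ the area of $S[s,s']$ is at most $c\int_s^{s'}|\ell|+c\rho$. By Stokes' theorem, $|\ell(s')-\ell(s)|$ is at most $c$ times this area. Gronwall's inequality, in either direction, gives (\ref{gronwall}).

Where $|s|\ge L+1$ we have $dA\le c\,\Omega$. So each of these two parts has area at most $c$ and contains a slice with $|\ell|\le c$. Now (\ref{gronwall}) gives the second assertion. It also shows that $S$ has area at most $ce^{cL}$, so that $\eta\cdot{\rm area}\,S\le c$.

For $|s|\le L$ we have $\Omega=\omega+O(\eta)$. Since $\Omega$ is positive on $S$, this gives the first inequality in (\ref{defect}). In the same region $J'=J_0+O(\eta)$, where $J_0\partial_s=F$ and $J_0|_\xi=j$. At a point of a regular slice let $n$ be the upward unit conormal. Then $(n,v)$ is an oriented orthonormal basis of $TS$, and $v=J_0n+O(\eta)$. With $u=\lambda_0(v)$ we obtain
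\[u=ds(n)+O(\eta)\ge-\tfrac12,\qquad \omega(n,v)=1-u^2+O(\eta).\]
Therefore
\[|v-F|^2=2(1-u)\le4(1-u^2)\le4|\omega(n,v)|+c\eta .\]
The second inequality in (\ref{defect}) follows from the coarea formula.
\end{proof}

We shall use the following elementary fact. If a covector $\nu$ satisfies $|\nu|\le b$ and $\nu(F)\ge\varepsilon>0$, then
\begin{equation}
\nu(v)\ge\varepsilon-b|v-F|\ge\frac\varepsilon2-\frac{b^2}{2\varepsilon}|v-F|^2 .
\label{covector}
\end{equation}
Apply this to $\lambda_0$ and use (\ref{gronwall}). For regular values we get
\begin{equation}
|\Gamma_{s'}|\le c\,\big(|\Gamma_s|+q(s')+1\big)\qquad\text{if }|s'-s|\le2 .
\label{short}
\end{equation}

The next lemma is the only place where virtual stability enters. Call an interval $[s,s']\subset[-L,L]$ with regular endpoints {\it cyclic} if the fundamental group of each component of $S[s,s']$ has cyclic image in $\pi_1(N)$. The trivial group counts as cyclic. A subinterval of a cyclic interval is cyclic if its endpoints are regular.

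\begin{Lemma}\label{long}
If $[s,s']$ is cyclic, then $|\Gamma_{s'}|\le c\,(|\Gamma_s|+q(s')+1)$, with $c$ independent of $s'-s$.
\end{Lemma}

\begin{proof}
Choose $b$ and $\varepsilon$ so that $|\lambda|,|f|\le b/2$ and $\lambda(F)\ge2\varepsilon>0$ in (\ref{vs}). Let $R$ be a component of $S[s,s']$, and let $p:R\to N$ be the projection. We claim that there are sections $\nu_k$ of $p^*T^*N$ such that, for large $k$,
\begin{equation}
|\nu_k|\le b,\qquad \nu_k(F)\ge\varepsilon,\qquad \int_R|d\nu_k|\le b\int_R|p^*\omega|+o(1).
\label{average}
\end{equation}
In the last inequality $\nu_k$ is regarded as a 1-form on $R$, and $k\to\infty$ with $R$ fixed.

If the image of $\pi_1(R)$ is trivial, lift $p$ to $\tilde N$ and pull back $\lambda$. Otherwise the image is infinite cyclic, because $N$ is aspherical. Let $\hat R\to R$ be the corresponding covering, with deck generator $g$. Then $p$ lifts to $\hat R\to\tilde N$, and we pull back $\lambda$ by this lift.

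Choose a smooth function $h:\hat R\to\re$ with $h\circ g=h+1$. Choose a smooth compactly supported function $\chi\ge0$ on $\re$ with integral one. The section
\[\nu_k=\frac1k\sum_{i\in\Z}(g^i)^*\big(\chi(h/k)\,\lambda\big)\]
descends to $R$. The total weight $\frac1k\sum_i\chi((h+i)/k)$ tends uniformly to one, which gives the first two inequalities in (\ref{average}). In $d\nu_k$, the terms in which $\lambda$ is differentiated add up to $p^*\omega$ times a weighted sum of values of $f$. The other terms add up to $O(1/k)$, since at each point there are $O(k)$ of them, each of size $O(k^{-2})$. This proves the claim.

Apply Stokes' theorem to $\nu_k$ on $R$, use (\ref{covector}) on the upper boundary, and let $k\to\infty$. Summing over the components gives
\[\frac\varepsilon2|\Gamma_{s'}|-\frac{b^2}{2\varepsilon}\,q(s')\le b\,|\Gamma_s|+b\int_{S[s,s']}\big|\,\omega|_S\big| .\]
The last term is bounded by (\ref{defect}).
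\end{proof}

\begin{Lemma}\label{count}
A family of pairwise disjoint intervals in $[-L+1,L-1]$, with regular endpoints and none of them cyclic, has at most $c$ members.
\end{Lemma}

\begin{proof}
By Lemma \ref{basic} and the coarea formula there are regular values $s_-\in(-L,-L+1)$ and $s_+\in(L-1,L)$ with $|\Gamma_{s_\pm}|\le c$. Non-contractible loops in $N$ have length bounded below. So the number $B$ of boundary circles of $S[s_-,s_+]$ that are non-contractible in $N$ is at most $c$.

Attach discs to the other boundary circles. This gives a compact surface $S'$ of total genus at most $G$ with $B$ boundary circles. The projection to $N$ extends continuously to $S'$.

A family of $k$ intervals as in the statement gives $k$ disjoint compact connected subsurfaces $R_i$ in the interior of $S'$. The fundamental group of each has non-cyclic image in that of its component of $S'$. If a boundary circle of $R_i$ is contractible in $S'$, it bounds a disc, and this disc contains none of the $R_j$. Add all such discs to $R_i$.

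The enlarged subsurfaces are still disjoint. Each is either a torus component of $S'$ or has negative Euler characteristic, and no adjacent complementary region is a disc. By additivity of the Euler characteristic, a component of $S'$ with genus $g'$ and $b'$ boundary circles contains at most $2g'+b'$ of them. Hence $k\le2G+B$.
\end{proof}

\subsection{End of the proof of the Theorem}

By (\ref{defect}) there is a constant $c_0$, independent of $L$, with $\int_{-L}^Lq<c_0$. Call a regular value $s$ {\it good} if $q(s)\le c_0$. Every open interval of length one in $[-L,L]$ contains good values. We claim that
\begin{equation}
|\Gamma_s|\le c\qquad\text{for all good }s\in[-L/2,L/2].
\label{bounded}
\end{equation}

Choose a good value $s_0\in(-L+1,-L+2)$. By Lemma \ref{basic} and (\ref{short}), $|\Gamma_{s_0}|\le c$. Suppose that a good value $s_i$ has been chosen. Let $\sigma_i$ be the supremum of the regular values $s\le L$ for which $[s_i,s]$ is cyclic. Then $\sigma_i>s_i$, because a thin neighbourhood of a regular slice consists of annuli.

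By Lemma \ref{long},
\[|\Gamma_s|\le c\,(|\Gamma_{s_i}|+1)\]
for all good $s\in[s_i,\sigma_i)$. If $\sigma_i>L/2$ we stop. Otherwise, one of these good values lies within distance one of $\sigma_i$. By (\ref{short}) the same estimate, with a larger constant, then holds for all good $s\in[\sigma_i,\sigma_i+1]$. We choose a good $s_{i+1}\in(\sigma_i,\sigma_i+1)$ and continue.

For any regular value $s_i'\in(\sigma_i,s_{i+1})$ the interval $[s_i,s_i']$ is not cyclic. These intervals are pairwise disjoint. By Lemma \ref{count} the process stops after a number of steps bounded independently of $L$. This proves (\ref{bounded}).

Finally choose a regular value $s\in[-L/2,L/2]$ with $q(s)\le c_0/L$. By Proposition \ref{curves}(c), some component $\gamma_L$ of $\Gamma_s$ is non-zero in $H_1(N;\Z)$. Its length is bounded below by a positive constant, and bounded above by (\ref{bounded}). Parametrised by arc length, it satisfies
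\[\int|\dot\gamma_L-F(\gamma_L)|^2\le c_0/L .\]
Let $L\to\infty$. By the Arzel\`a--Ascoli theorem a subsequence converges uniformly to a loop of positive period, and this loop is an integral curve of $F$. It is freely homotopic to $\gamma_L$ for large $L$ in the subsequence, so it is not contractible. \qed

\end{document}
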